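\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\EN}{E^{(N)}}

\begin{document}

\title[Microcanonical measures at all energies]{Microcanonical measures at all energies and K\"ahler-Einstein metrics at negative temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a large deviation principle for the microcanonical measures defined by the Slater determinant of a big line bundle. It holds at every positive energy and for energy shells of any subexponential thickness. In particular, this settles Berman's conjecture on the high energy regime of a Fano variety, in all dimensions and with exponential convergence. We also prove the conjectured large deviation principle for the Gibbs measures at negative temperature, in the optimal range. It follows that a log Fano variety is uniformly Gibbs stable iff it is K-stable, and that its K\"ahler-Einstein volume form is then the limit of the canonical point processes. The proofs rest on an elementary inequality involving the hypersurface through all but one of the random points.
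\end{abstract}

\maketitle

\section{Introduction}

In \cite{B25} Berman proposed to construct (twisted) K\"ahler-Einstein metrics by sampling a large number of points uniformly from a shell of configurations of prescribed energy. He proved convergence at low energy, where the temperature is positive. The K\"ahler-Einstein metrics of Fano varieties lie at high energy, where the temperature is negative, and there he conjectured convergence and proved it for curves. The purpose of this paper is to treat all energies, in all dimensions. The same method proves the older conjecture of \cite{B18} on the canonical ensemble at negative temperature.

\subsection{Complex-geometric setup}

We work in the setup of \cite{B25}. Let $L$ be a big line bundle on a projective manifold $X$ of dimension $n$, let $\|\cdot\|$ be a smooth metric on $L$ with curvature form $\theta\in c_1(L)$, and put $N:=\dim H^0(X,kL)$. All limits are taken as $k\to\infty$. Let $dV$ be a probability measure on $X$ with divisorial singularities: locally its density is comparable to $\prod_i|f_i|^{-2c_i}$, with $f_i$ holomorphic and $c_i\in\R$.

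By pulling back to a projective resolution, this covers Moishezon manifolds as well as projective klt pairs. If $L$ is only a $\mathbb{Q}$-line bundle, $k$ runs through the multiples of a fixed integer. By the \emph{Fano setup} we mean that $(X,\Delta)$ is a klt log Fano pair, $L=-(K_X+\Delta)$ and $dV$ is induced by the metric on $L$.

\subsubsection{Energy}

Let $\Psi(x_1,\dots,x_N):=\det(\Psi_i(x_j))$, where $(\Psi_i)$ is an $L^2(dV)$-orthonormal basis of $H^0(X,kL)$, and set
\[
\EN:=-\frac{1}{Nk}\log\|\Psi\|^2,\qquad \delta_N:=\frac1N\sum_{i=1}^N\delta_{x_i}\in\cP(X).
\]
Here $\cP(X)$ is the space of probability measures, with a metric $d$ defining the weak topology. We write $E(\mu)\in[0,\infty]$ for the pluricomplex energy of $\mu$ (formula \ref{eq:E}) and $e_0:=E(dV)$.

\subsubsection{Entropy}

Let $D(\mu)\in[0,\infty]$ be the relative entropy $\int\log(\mu/dV)\,\mu$ and let $S(\mu):=-D(\mu)$. Set
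\[
S(e):=\sup\{S(\mu):E(\mu)=e\}
\]
and denote by $\mathcal{M}^e$ the set of \emph{maximum entropy measures} of energy $e$, i.e. those attaining the sup. The free energy is $F(\beta):=\inf F_\beta$, where $F_\beta:=\beta E+D$ on $\{D<\infty\}$ and $F_\beta:=\infty$ elsewhere.

\subsubsection{The interpolating hypersurface}

If $\Psi(x_1,\dots,x_N)\neq0$, which holds almost everywhere, there is a unique divisor $H_N\in|kL|$ through $x_1,\dots,x_{N-1}$. Let $s$ be a section defining it, with $\sup_X\|s\|=1$, and set
\begin{equation}\label{eq:uN}
u_N:=k^{-1}\log\|s\|^2,\qquad\text{so that}\qquad\theta+dd^cu_N=k^{-1}[H_N].
\end{equation}
Convergence of the currents $k^{-1}[H_N]$ will always mean convergence of $u_N$ in $L^1(X)$.

\subsection{Main results for the microcanonical ensemble}

Given an open interval $J_N$, the microcanonical measure $\mu^{(N)}_{J_N}$ is $dV^{\otimes N}$ conditioned on the shell $\{\EN\in J_N\}$.

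\begin{thm}\label{thm:micro}
Let $e\in]0,\infty[$ and let $\epsilon_N\in]0,\infty]$ converge in $[0,\infty]$, with $\epsilon_N\geq \exp(-o(N))$. Take $J_N=]e-\epsilon_N,e[$ if $e\leq e_0$, or $J_N=]e,e+\epsilon_N[$ if $e\geq e_0$. Then
\[
\lim_{N\to\infty}N^{-1}\log\int_{\{\EN\in J_N\}}dV^{\otimes N}=S(e)>-\infty.
\]
If $L$ is nef, or if the shell is of the first kind, then $\mathcal{M}^e$ is compact and non-empty, and for every $\eta>0$ there is $C>0$ such that, for $N$ large,
\[
\mu^{(N)}_{J_N}\{d(\delta_N,\mathcal{M}^e)\geq\eta\}\leq Ce^{-N/C}.
\]
\end{thm}

The main probabilistic theorem of \cite{B25} (Theorem 1.1 there) is the case where $e\leq e_0$ and $\epsilon_N$ is constant, with the exponential estimate for $e<e_0$.

Now let $X$ be a Fano variety with log terminal singularities and assume, as in \cite{B25}, that $\theta\geq0$ and $e_0>0$. Let $e_c$ be the smallest energy of a normalized K\"ahler-Einstein volume form, with $e_c=\infty$ if there is none. By \cite[Thm 1.4]{B25}, $\mathcal{M}^e$ consists of a single measure $\mu^e$ in each of the following cases:
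\begin{equation}\label{eq:cases}
0<e<e_c;\qquad e=e_c<\infty\text{ and }\mathrm{Aut}(X)_0\text{ is trivial};\qquad e=e_c<\infty\text{ and }\theta>0\text{ on }X_{\mathrm{reg}}.
\end{equation}
Moreover, $\mu^e$ is the normalized volume form of a solution $\omega^e$ of Aubin's equation $\mathrm{Ric}\,\omega=-\beta\omega+(1+\beta)\theta$, with $\beta=\beta(e)$, and $\omega^{e_c}$ is K\"ahler-Einstein.

\begin{cor}\label{cor:fano}
Conjecture 1.6 of \cite{B25} holds. More precisely, in each of the cases \ref{eq:cases} and for the shells of Theorem \ref{thm:micro}, the normalized logarithm of the volume of the shell tends to $S(e)$, while $\delta_N\to\mu^e$ and $k^{-1}[H_N]\to\omega^e$ exponentially in probability.
\end{cor}

These results come from a Large Deviation Principle (LDP). All our LDPs have speed $N$. Let $u_\theta$ be the largest non-positive $\theta$-psh function and set
\[
\lambda:=\sup\Big\{\gamma>0:\int_Xe^{-\gamma u_\theta}dV<\infty\Big\}\in]0,\infty].
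\]
We have $\lambda=\infty$ iff $u_\theta$ has no Lelong numbers, i.e. iff $L$ is nef. We use the convention $\infty\cdot0=0$.

\begin{thm}\label{thm:LDP}
Let $L$ be big.
\begin{enumerate}
\item[(i)] Under $dV^{\otimes N}$ the pair $(\delta_N,\EN)$ satisfies a LDP on $\cP(X)\times\R$ with good rate function
\[
I(\mu,e)=D(\mu)+\lambda\,(e-E(\mu))\ \text{ if }E(\mu)\leq e,\qquad I(\mu,e)=\infty\ \text{ otherwise.}
\]
The energy $\EN$ satisfies a LDP with rate function $-S(e)$.
\item[(ii)] Let $J_N=]a_N,b_N[$, where $a_N\to a\in[-\infty,\infty[$, $b_N\to b\in]0,\infty]$ and $b_N-a_N\geq \exp(-o(N))$. Put $J:=[a,b]\cap\R$ and $S(J):=\sup_{e\in J}S(e)$. Then $N^{-1}\log dV^{\otimes N}\{\EN\in J_N\}\to S(J)$, and under $\mu^{(N)}_{J_N}$ the empirical measure satisfies a LDP with rate function
\[
I_J(\mu)=S(J)-S(\mu)+\lambda\,(a-E(\mu))_+\ \text{ if }E(\mu)\leq b,\qquad I_J(\mu)=\infty\ \text{ otherwise.}
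\]
\end{enumerate}
\end{thm}

When $L$ is nef, $I_J$ is the familiar microcanonical rate function: up to a constant it is $-S$ on $\{E\in J\}$, and it is infinite elsewhere. When $L$ is not nef and $a>0$, the theorem shows that this formula must be corrected. The reason is that a vanishing fraction of the points, close to the poles of $u_\theta$, can carry a positive amount of energy.

\subsection{Main results for the canonical ensemble}

For $\beta\in\R$ set
\[
Z_{N,\beta}:=\int_{X^N}e^{-\beta N\EN}dV^{\otimes N},\qquad\nu^{(N)}_\beta:=Z_{N,\beta}^{-1}\,e^{-\beta N\EN}dV^{\otimes N}.
\]
The analytic stability threshold is $\delta^A:=\sup\{\gamma:F(-\gamma)>-\infty\}$. It is strictly positive.

\begin{thm}\label{thm:canonical}
Let $L$ be big and $\beta>-\delta^A$. Then $Z_{N,\beta}$ is finite for $N$ large,
\[
-\lim_{N\to\infty}N^{-1}\log Z_{N,\beta}=F(\beta),
\]
and under $\nu_\beta^{(N)}$ the empirical measure satisfies a LDP with rate function $F_\beta-F(\beta)$. If $\beta<-\delta^A$, then $N^{-1}\log Z_{N,\beta}\to\infty$.
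\end{thm}

The end point cannot be included. For $L=-K_{\mathbb{P}^1}$ one has $\delta^A=1$ and $F(-1)>-\infty$, but $Z_{N,-1}=\infty$ for all $N$ (see \cite[Thm 1.3]{ABS}).

Let $\gamma_N:=\sup\{\gamma:Z_{N,-\gamma}<\infty\}$ be the microscopic stability threshold, and let $\delta$ be the algebraic stability threshold of \cite{FO,BJ}, recalled in Section \ref{sec:gibbs}. A log Fano pair is called \emph{uniformly Gibbs stable} if $\liminf\gamma_N>1$.

\begin{cor}\label{cor:gibbs}
In general, $\delta^A\leq\liminf\gamma_N\leq\limsup\gamma_N\leq\delta$. As a consequence:
\begin{itemize}
\item If $X$ and $dV$ are smooth and $L$ is ample, then $\gamma_N\to\delta$.
\item A log Fano pair is uniformly Gibbs stable iff it is K-stable. In that case, under $\nu^{(N)}_{-1}$, the currents $k^{-1}[H_N]$ converge to the K\"ahler-Einstein metric and $\delta_N$ converges to its normalized volume form, both exponentially in probability.
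\end{itemize}
\end{cor}

Along the way we obtain a solution of the Calabi-Yau equation from independent points.

\begin{thm}\label{thm:CY}
Let $L$ be big, let $D(\mu)<\infty$ and let $x_1,\dots,x_N$ be independent with law $\mu$. Then $\EN\to E(\mu)$ in mean, and $k^{-1}[H_N]$ converges in probability to the unique positive current $\omega\in c_1(L)$ whose non-pluripolar product satisfies $\omega^n=\vol(L)\mu$.
\end{thm}

\subsection{Relations to previous results}

\subsubsection{The two ensembles}

For continuous mean field energies the microcanonical LDP is due to Eyink-Spohn and Ellis-Haven-Turkington \cite{ES,EHT}. In the present singular setting Theorem \ref{thm:canonical} is due to Berman when $\beta>0$ \cite{B17,B18}, and the low energy theorem of \cite{B25} is deduced from that case through the equivalence of ensembles. For $\beta<0$ Theorem \ref{thm:canonical} was known for log Fano curves \cite{B23}, building on the theory of point vortices \cite{CLMP,Ki}. This gives the convergence of the volumes and, if $\theta>0$, of $\delta_N$ in Corollary \ref{cor:fano} when $n=1$ and $e<e_c$ \cite[Thm 1.7]{B25}. In higher dimensions the convergence results of \cite{B23,B25} at negative temperature are conditional. We do not use the equivalence of ensembles, which is why no concavity of $S(e)$ is required. For point vortices, regularized ensembles beyond the range of equivalence were studied in \cite{KL}.

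\subsubsection{Gibbs stability}

The identity $\liminf\gamma_N=\delta^A$ for Fano manifolds and the convergence of $\delta_N$ in Corollary \ref{cor:gibbs} were conjectured in \cite{B18}; see \cite{ABS} for a recent account. The inequality $\limsup\gamma_N\leq\delta$ is due to Fujita-Odaka \cite{FO}, with an analytic counterpart in \cite{Bq}. What is new here is the lower bound. Beyond curves, Gibbs stability had been verified for exceptional log Fano manifolds and for certain Fermat quotients \cite{ABS}. We quote the equality $\delta^A=\delta$ in the smooth ample case from Zhang \cite{Z}; see \cite{DaZ} for these invariants on klt pairs. Whenever this equality holds, Corollary \ref{cor:gibbs} gives $\gamma_N\to\delta$.

\subsubsection{Outline of the proof}

The difficulty is to bound $\EN$ from above. As is common in random matrix theory (e.g. \cite{TV}), we write the determinant as the product of the distances from each column to the span of the preceding ones. The main observation is that the section defining $H_N$ bounds all these distances from below at once, for any choice of Hermitian norm on $H^0(X,kL)$. On the event that $u_N$ is close to a given function $u$, we can then choose a norm adapted to $u$ and integrate out one point at a time. The resulting bound for the integral of $e^{\gamma N\EN}$ is, roughly, the $N$th power of the Moser-Trudinger functional $e^{\gamma\cE(u)}\int e^{-\gamma u}dV$ (Section \ref{sec:basic}). Section \ref{sec:uniform} shows that few such events are needed, using Demailly's approximation technique \cite{Dem} and Witt Nystr\"om's Chebyshev transform \cite{WN}. The theorems are deduced in Sections \ref{sec:iid}--\ref{sec:can}.

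\section{Preliminaries}

We write $\Prob$ for $dV^{\otimes N}$. The letters $C$ and $c$ denote positive constants that may change from line to line. They never depend on $k$, on the level $t$ used below, or on the functions being estimated. For large deviations we refer to \cite{DZ}.

\subsection{The reference measure}

Fix a smooth probability volume form $dV_0$. By resolution of singularities the density $dV/dV_0$ is in $L^p$ for some $p>1$, and a small negative power of it is integrable. H\"older's inequality thus gives $\kappa>0$ such that
\begin{equation}\label{eq:compare}
\int g^\kappa dV\leq C\Big(\int g\,dV_0\Big)^\kappa,\qquad\int g^\kappa dV_0\leq C\Big(\int g\,dV\Big)^\kappa\qquad(g\geq0).
\end{equation}
The second inequality and the submean inequality for $\|s\|^{2\kappa}$ give the Bernstein-Markov property: $\sup\|s\|^2\leq e^{o(k)}\int\|s\|^2dV$ on $H^0(X,kL)$.

\subsection{Pluripotential theory}\label{sec:pp}

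We use the following facts from \cite{BEGZ,BBGZ}. The set
\[
\cK:=\{u\in\PSH(X,\theta):\sup\nolimits_Xu=0\}
\]
is compact in $L^1(X)$. Put $\MA(u):=(\theta+dd^cu)^n/\vol(L)$ and let $\cE:\PSH(X,\theta)\to[-\infty,\infty[$ be the primitive of $\MA$ with $\cE(u_\theta)=0$. It is increasing, it is continuous along decreasing sequences and $\cE(u+a)=\cE(u)+a$ for $a\in\R$.

For $w\in C^0(X)$ let $Pw$ be the largest $\theta$-psh function below $w$. Given $u\in\cK$, there are continuous functions $w>u$ decreasing to $u$. Since $u\leq Pw\leq w$, we then have $\cE(Pw)\to\cE(u)$. By Hartogs' lemma each set $\{u'\in\cK:u'\leq w\}$ is a neighborhood of $u$.

The pluricomplex energy is the convex lsc functional
\begin{equation}\label{eq:E}
E(\mu):=\sup_{\cE(u)>-\infty}\Big(\cE(u)-\int u\,\mu\Big)=\sup_{w\in C^0(X)}\Big(\cE(Pw)-\int w\,\mu\Big).
\end{equation}
It is infinite on Dirac masses. If $E(\mu)<\infty$, then $u$ attains the first sup iff $\MA(u)=\mu$, and this equation has a unique solution $u_\mu\in\cK$, which has finite energy.

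Finally, $\MA(u_\theta)$ is carried by $\{u_\theta=0\}$ and has bounded density with respect to $dV_0$ \cite{B09}. Hence it has energy zero and finite entropy.

\subsection{Moser-Trudinger inequalities}

By the uniform version of Skoda's theorem and \ref{eq:compare}, we can fix $\alpha>0$ such that
\begin{equation}\label{eq:skoda}
\int e^{-\alpha u}dV\leq C\qquad(u\in\cK).
\end{equation}
Formula \ref{eq:E} and the Gibbs variational principle give, as in \cite{B13},
\begin{equation}\label{eq:dual}
-F(-\gamma)=\sup_{w\in C^0(X)}\Big(\gamma\cE(Pw)+\log\int e^{-\gamma w}dV\Big)\qquad(\gamma>0).
\end{equation}
Since $w\geq Pw$ and $\cE(Pw)\leq\sup Pw$, the right hand side is finite for $\gamma=\alpha$. So $\delta^A\geq\alpha$, and measures of finite entropy have finite energy. Letting $w$ decrease to $u_\theta$ shows that $\delta^A\leq\lambda$.

We also need the following non-sharp inequality. For every $\gamma\in]0,\lambda[$,
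\begin{equation}\label{eq:MT}
\log\int e^{-\gamma u}dV\leq C_\gamma\,(1-\cE(u))\qquad(u\in\PSH(X,\theta),\ u\leq0).
\end{equation}
Indeed, the inequality of \cite{DGL}, extended to big classes in \cite[Thm 2.11]{DL} and \cite[Thm 3.5]{DTT}, says that
\[
\int\exp\big(c\,|\cE(u)|^{-1/n}(u_\theta-u)^{1+1/n}\big)dV_0\leq C
\]
when $\sup u=-1$ and $\cE(u)>-\infty$. By Young's inequality and \ref{eq:compare}, $\log\int e^{p(u_\theta-u)}dV\leq C_p(1-\cE(u))$ for all $p>0$ and all $u\leq0$. Now \ref{eq:MT} follows from H\"older's inequality and the definition of $\lambda$.

\subsection{Norms on spaces of sections}

For $w\in C^0(X)$ and $s\in H^0(X,kL)$ put $\|s\|_w^2:=\sup_X\|s\|^2e^{-kw}$, and set
\[
\cL_k(w):=\max\Big\{\frac1{Nk}\log|\det(s_1,\dots,s_N)|^2:\ \|s_i\|_w\leq1\Big\},
\]
where the determinant is taken relative to the basis $(\Psi_i)$. Fix a maximizing basis $(s_i)$ and let $|\cdot|_w$ be the Hermitian norm for which it is orthonormal. By Cramer's rule, the coordinates in this basis of a section $s$ have modulus at most $\|s\|_w$. Hence
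\begin{equation}\label{eq:auer}
N^{-1}|s|_w^2\leq\|s\|_w^2\leq N|s|_w^2.
\end{equation}
Up to an error $O(k^{-1}\log N)$, the number $\cL_k(w)$ is therefore $(Nk)^{-1}$ times the logarithm of the ratio between the volumes of the unit balls of $\|\cdot\|_w$ and of $L^2(dV)$. By \cite[Thm A]{BB} and the Bernstein-Markov property,
\begin{equation}\label{eq:BB}
\lim_{k\to\infty}\cL_k(w)=\cE(Pw).
\end{equation}
Changing basis in the Slater determinant gives
\begin{equation}\label{eq:change}
\EN=\cL_k(w)-\frac1{Nk}\log\|\det(s_i(x_j))\|^2.
\end{equation}
Hadamard's inequality then yields the well-known lower bound
\begin{equation}\label{eq:hadamard}
\EN\geq\cL_k(w)-\int w\,\delta_N-k^{-1}\log N.
\end{equation}
From now on $k$ is so large that $N^{1/k}\leq2$ and, by the case $w=0$ of \ref{eq:hadamard}, $\EN\geq-1$.

\section{The basic inequality}\label{sec:basic}

Formula \ref{eq:uN} defines a continuous map $u_N:\{\Psi\neq0\}\to\cK$.

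\begin{prop}\label{prop:basic}
Let $\nu$ be a finite measure on $X$, let $w\in C^0(X)$ and let $\gamma,M>0$. Set
\[
\Omega:=\Big\{\Psi\neq0,\quad u_N\leq w,\quad\int_Xe^{-\gamma u_N}\nu\leq M\Big\}\subset X^N.
\]
Then
\[
\int_\Omega e^{\gamma N\EN}\nu^{\otimes N}\leq\big(N^{\gamma/k}e^{\gamma\cL_k(w)}M\big)^N.
\]
\end{prop}

\begin{proof}
For $1\leq j\leq N$ define a function on $X$, depending only on $x_1,\dots,x_{j-1}$, by
\[
B_j(y):=\sup\big\{\|s(y)\|^2:\ |s|_w\leq1,\ s(x_1)=\dots=s(x_{j-1})=0\big\}.
\]
In unit frames of $kL$, this is the squared distance in $\mathbb{C}^N$ from the vector $(s_i(y))_i$ to the span of the vectors $(s_i(x_l))_i$ with $l<j$. Hence $\|\det(s_i(x_j))\|^2=\prod_jB_j(x_j)$ and, by \ref{eq:change},
\[
e^{\gamma N\EN}=e^{\gamma N\cL_k(w)}\prod_{j=1}^NB_j(x_j)^{-\gamma/k}.
\]

Suppose that $(x_1,\dots,x_N)\in\Omega$ and let $s$ be the section in \ref{eq:uN}. It vanishes at $x_1,\dots,x_{N-1}$, and $|s|_w^2\leq N$ by \ref{eq:auer}. Thus $N^{-1/2}s$ is a candidate for every $B_j$, so that $B_j\geq N^{-1}e^{ku_N}$ on $X$. It follows that, for all $j$,
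\begin{equation}\label{eq:adapted}
\int_XB_j^{-\gamma/k}\nu\leq N^{\gamma/k}M.
\end{equation}

The condition \ref{eq:adapted} involves only $x_1,\dots,x_{j-1}$. Define $g_j(x_1,\dots,x_j)$ on $X^j$ to be $B_j(x_j)^{-\gamma/k}$ when \ref{eq:adapted} holds and $0$ otherwise. Then
\[
1_\Omega\,e^{\gamma N\EN}\leq e^{\gamma N\cL_k(w)}\prod_jg_j,\qquad\int_Xg_j(x_1,\dots,x_{j-1},\cdot)\,\nu\leq N^{\gamma/k}M
\]
everywhere. Integrate over $x_N,x_{N-1},\dots,x_1$, in this order.
\end{proof}

Take $\nu=dV$ and $\gamma=\alpha$, and let $M$ be the constant in \ref{eq:skoda}. The case $w=0$ gives the first of the following bounds, and the inequality $\EN\geq-1$ gives the second, for every $w\in C^0(X)$:
\begin{equation}\label{eq:crude}
Z_{N,-\alpha}\leq e^{CN},\qquad\Prob\{u_N\leq w\}\leq e^{N(C+\alpha\cL_k(w))}.
\end{equation}

\section{Uniform estimates}\label{sec:uniform}

\subsection{A uniform upper bound on $\cL_k$}

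We need one half of \ref{eq:BB} uniformly in $w$. The argument is an Archimedean analog of one used by Blum-Jonsson for filtrations \cite{BJ}.

\begin{lem}\label{lem:cheb}
For every $\eta>0$ there is $k_0$ such that
\[
\cL_k(w)\leq\cE(Pw)+\eta t
\]
for all $k\geq k_0$, all $t\geq1$ and all $w\in C^0(X)$ with $-t\leq w\leq0$.
\end{lem}

\begin{proof}
Fix local coordinates $z$ and a trivialization of $L$ near some point. Let $\Sigma_k$ be the set of $p\in k^{-1}\mathbb{Z}^n$ for which $H^0(X,kL)$ contains a section of the form $z^{kp}+{}$lexicographically higher terms. It has $N$ elements. Let $c^w_k(p)$ be the infimum of $k^{-1}\log\|s\|_w^2$ over such sections, and let $\Sigma$ be the interior of the Okounkov body of $L$, so that $N\sim|\Sigma|k^n$. We use the following results from \cite[Thms 1.2--1.4 and Section 4]{WN}.
\begin{itemize}
\item If $K\subset\Sigma$ is compact, then $K\cap k^{-1}\mathbb{Z}^n\subset\Sigma_k$ for $k$ large.
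\item There is a finite convex function $c^w$ on $\Sigma$ such that $c_k^w(p_k)\to c^w(p)$ whenever $\Sigma_k\ni p_k\to p\in\Sigma$.
\item $-\cE(Pw)=|\Sigma|^{-1}\int_\Sigma(c^w-c^0)$.
\end{itemize}
Taking powers of sections shows that $c_k^w\geq c^w$ on $\Sigma_k\cap\Sigma$. Also $0\leq c^w_k-c^0_k\leq t$, and hence $0\leq c^w-c^0\leq t$.

Choose a basis $\sigma=(\sigma_p)_{p\in\Sigma_k}$ with $\sigma_p=z^{kp}+\cdots$. Its Gram determinant for $|\cdot|_w$ equals $|\det\sigma|^2e^{-Nk\cL_k(w)}$. It also equals the product of the squared distances from $\sigma_p$ to the span of the $\sigma_{p'}$ with $p'>p$. By \ref{eq:auer},
\[
\cL_k(0)-\cL_k(w)\geq\frac1N\sum_{p\in\Sigma_k}(c_k^w-c_k^0)(p)-2k^{-1}\log N.
\]
Fix a compact convex set $K\subset\Sigma$ with $|K|\geq(1-\eta/2)|\Sigma|$ and discard the terms with $p\notin K$, which are non-negative. Since $\cL_k(0)\to0$ and $c_k^0\to c^0$ uniformly on $K$,
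\[
-\cL_k(w)\geq\frac1N\sum_{p\in K\cap k^{-1}\mathbb{Z}^n}(c^w-c^0)(p)-o(1),
\]
with $o(1)$ independent of $w$. The convex functions $c^w/t$ and $c^0/t$ are uniformly bounded on a fixed neighborhood of $K$, hence uniformly Lipschitz on $K$. The Riemann sum therefore differs from $|\Sigma|^{-1}\int_K(c^w-c^0)$ by at most $o(1)t$, uniformly in $w$ and $t$. This last quantity is at least $-\cE(Pw)-\eta t/2$.
\end{proof}

\subsection{Small nets of weights}

\begin{lem}\label{lem:net}
Let $0<\gamma<\gamma'$. There is $C>0$ and, for each integer $t\geq1$, a set $\cW_t$ of at most $e^{Ct}$ continuous functions $X\to[-t,0]$ with the following property. For every $u\in\cK$ there is $w\in\cW_t$ such that $u\leq w$ and
\[
\Big(\int e^{-\gamma\max\{u,-t\}}dV\Big)^{1/\gamma}\leq C\Big(\int e^{-\gamma'w}dV\Big)^{1/\gamma'}.
\]
\end{lem}

\begin{proof}
Put $v:=\max\{u,-t\}$. By H\"older's inequality and \ref{eq:compare} it is enough to arrange that $v\leq w$ and $\int e^{m(w-v)}dV_0\leq C$, for a large fixed integer $m$ depending on $\gamma$ and $\gamma'$.

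The function $v$ is $\omega$-psh for a fixed K\"ahler form $\omega\geq\theta$. By the Ohsawa-Takegoshi theorem, in the form used for Demailly's global approximation theorem \cite{Dem}, there are a sufficiently positive Hermitian line bundle $A$ and a constant $C_1$, independent of $v$, with the following property. For each $x\in X$ there is $\sigma\in H^0(X,A)$ with
\[
\|\sigma(x)\|^2=e^{mv(x)},\qquad Q_v(\sigma):=\int\|\sigma\|^2e^{-mv}dV_0\leq C_1.
\]
For a positive Hermitian form $Q$ on $H^0(X,A)$ let $B_Q(x):=\sup_{\sigma\neq0}\|\sigma(x)\|^2/Q(\sigma)$. Then
\[
e^{mv}\leq C_1B_{Q_v},\qquad\int B_{Q_v}e^{-mv}dV_0=\dim H^0(X,A).
\]

We have $Q_0\leq Q_v\leq e^{mt}Q_0$. The Hermitian forms between $Q_0$ and $e^{mt}Q_0$ lie in a ball of radius $e^{mt}$, for the operator norm defined by $Q_0$, in a vector space of fixed dimension. So they admit a $1/2$-net with at most $e^{Ct}$ elements. Let $\cW_t$ consist of the truncations to $[-t,0]$ of the functions $m^{-1}\log(2C_1B_Q)$, for $Q$ in the net. If $Q$ is within distance $1/2$ of $Q_v$, then $Q_v/2\leq Q\leq2Q_v$. Since $-t\leq v\leq0$, the corresponding $w$ satisfies $e^{mv}\leq e^{mw}\leq4C_1B_{Q_v}$, as required.
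\end{proof}

\subsection{The singularities of the interpolating hypersurface}

Given $\gamma_1\in]0,\lambda[$ and $u\in\cK$, let $\tau(u)$ be the smallest integer $T\geq1$ such that
\[
dV\{u<-t\}\leq e^{-\gamma_1t}\quad\text{for all integers }t\geq T,
\]
with $\tau(u)=\infty$ if there is no such $T$.

\begin{prop}\label{prop:tail}
For every $\gamma_1\in]0,\lambda[$ there are $c,C,k_0>0$ such that
\[
\Prob\{\tau(u_N)\geq T\}\leq e^{N(C-cT)}\qquad(k\geq k_0,\ T=1,2,\dots).
\]
In particular, $\tau(u_N)$ is almost surely finite for $k\geq k_0$.
\end{prop}

\begin{proof}
Fix $\gamma_1<\gamma_2<\gamma_3<\lambda$ and apply Lemma \ref{lem:net} to the pair $\gamma_2<\gamma_3$. Suppose that $u\in\cK$ satisfies $dV\{u<-t\}>e^{-\gamma_1t}$, and let $w\in\cW_t$ correspond to $u$. By \ref{eq:MT}, applied to $Pw\leq w$,
\[
(1-\gamma_1/\gamma_2)\,t\leq\gamma_2^{-1}\log\int e^{-\gamma_2\max\{u,-t\}}dV\leq C(1-\cE(Pw)).
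\]
Thus $\cE(Pw)\leq C-2c_1t$ for some $c_1>0$. By Lemma \ref{lem:cheb}, $\cL_k(w)\leq C-c_1t$ for $k\geq k_0$, with $k_0$ independent of $t$ and $w$. Summing the second bound in \ref{eq:crude} over all such $w\in\cW_t$ gives
\[
\Prob\big\{dV\{u_N<-t\}>e^{-\gamma_1t}\big\}\leq e^{Ct}e^{N(C-\alpha c_1t)}.
\]
For $N$ large this is at most $e^{N(C-\alpha c_1t/2)}$ for all $t\geq 1$. If $T\geq2$, sum over $t\geq T-1$. The case $T=1$ is trivial after increasing $C$.
\end{proof}

\subsection{An upper bound on the partition function}

\begin{prop}\label{prop:Z}
If $0<\gamma<\delta^A$, then $Z_{N,-\gamma}\leq e^{CN}$ for $k$ large.
\end{prop}

\begin{proof}
Fix $\gamma<\gamma'<\gamma_1<\delta^A\leq\lambda$. Define $\tau$ using $\gamma_1$ and apply Lemma \ref{lem:net} to the pair $\gamma'<\gamma_1$. If $\tau(u)=t$, then
\[
\int_{\{u<-t\}}e^{-\gamma'u}dV\leq\sum_{j\geq t}e^{\gamma'(j+1)-\gamma_1j}\leq C.
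\]
Let $w\in\cW_t$ correspond to $u$. Using \ref{eq:dual} at $\gamma_1$ in the last step,
\[
\int e^{-\gamma'u}dV\leq C\int e^{-\gamma'\max\{u,-t\}}dV\leq C\Big(\int e^{-\gamma_1w}dV\Big)^{\gamma'/\gamma_1}\leq Ce^{-\gamma'\cE(Pw)}.
\]
Hence $\Omega_t:=\{\tau(u_N)=t\}$ is covered by at most $e^{Ct}$ sets as in Proposition \ref{prop:basic}, with exponent $\gamma'$ and $M=Ce^{-\gamma'\cE(Pw)}$. By Lemma \ref{lem:cheb}, for any $\eta>0$, all $k\geq k_0(\eta)$ and all $t$,
\[
\int_{\Omega_t}e^{\gamma'N\EN}dV^{\otimes N}\leq\exp(Ct+CN+\gamma'\eta Nt).
\]
H\"older's inequality and Proposition \ref{prop:tail} now give
\[
\int_{\Omega_t}e^{\gamma N\EN}dV^{\otimes N}\leq\exp\big(CN+Ct+\gamma\eta Nt-(1-\gamma/\gamma')cNt\big),
\]
where $c$ and $C$ do not depend on $\eta$. Choose $\eta$ with $2\gamma\eta=(1-\gamma/\gamma')c$. For $N$ large the right hand side is at most $e^{CN-t}$. The sets $\Omega_t$ cover $X^N$ up to a null set, so summing over $t$ concludes the proof.
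\end{proof}

\section{Large deviations for independent points}\label{sec:iid}

\subsection{The upper bound}

Consider the random variable $Y_N:=(\delta_N,\EN,u_N)$ with values in $\cP(X)\times\R\times\cK$, and its local rate
\[
R(y):=-\inf_{U}\limsup_{N\to\infty}N^{-1}\log\Prob\{Y_N\in U\},
\]
where $U$ ranges over the open neighborhoods of $y$. The function $R$ is lsc.

\begin{prop}\label{prop:local}
We have $R(\mu,e,u)=\infty$ unless $D(\mu)<\infty$, $E(\mu)\leq e$ and $\cE(u)>-\infty$. When these three conditions hold,
\begin{equation}\label{eq:local}
R(\mu,e,u)\geq D(\mu)+\lambda\Big(e-\cE(u)+\int u\,\mu\Big).
\end{equation}
\end{prop}

\begin{proof}
Sanov's theorem gives $R\geq D(\mu)$. If $e<E(\mu)$, choose $w$ with $\cE(Pw)-\int w\,\mu>e$. By \ref{eq:BB} and \ref{eq:hadamard}, $Y_N$ then avoids a neighborhood of $(\mu,e,u)$ for $N$ large. Next, for continuous $w>u$, Hartogs' lemma and \ref{eq:crude} give $R\geq-C-\alpha\cE(Pw)$. Letting $w$ decrease to $u$ shows that $R=\infty$ if $\cE(u)=-\infty$.

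Now assume the three conditions. Fix $0<\gamma<\gamma_1<\lambda$, an integer $T\geq1$, a number $\eta>0$ and $f,w\in C^0(X)$ with $w>u$. The number $M:=e^\eta\int e^{f-\gamma u}dV$ is finite by \ref{eq:MT}. The functions $e^{-\gamma u'}$ with $\tau(u')\leq T$ are uniformly integrable with respect to $dV$, and convergence in $\cK$ implies convergence in measure. By Vitali's theorem and Hartogs' lemma there is thus a neighborhood $U$ of $(\mu,e,u)$ such that every $(\mu',e',u')\in U$ with $\tau(u')\leq T$ satisfies
\[
u'\leq w,\qquad\int e^{f-\gamma u'}dV\leq M,\qquad\gamma e'+\int f\mu'\geq\gamma e+\int f\mu-\eta.
\]
Proposition \ref{prop:basic} with $\nu=e^fdV$ gives
\[
\Prob\{Y_N\in U,\ \tau(u_N)\leq T\}\leq\exp\Big(-N\Big(\gamma e+\int f\mu-\eta\Big)\Big)\big(N^{\gamma/k}e^{\gamma\cL_k(w)}M\big)^N.
\]
Together with Proposition \ref{prop:tail} and \ref{eq:BB}, this yields
\[
R(\mu,e,u)\geq\min\Big\{cT-C,\ \gamma\big(e-\cE(Pw)\big)+\int f\mu-\log\int e^{f-\gamma u}dV-2\eta\Big\}.
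\]
Let $T\to\infty$ and $\eta\to0$, let $w$ decrease to $u$, and then take the sup over $f$. The sup of $\int f\mu-\log\int e^{f-\gamma u}dV$ is the relative entropy of $\mu$ with respect to the finite measure $e^{-\gamma u}dV$, namely $D(\mu)+\gamma\int u\,\mu$. This proves \ref{eq:local} with $\gamma$ in place of $\lambda$. The factor multiplying $\gamma$ is non-negative by \ref{eq:E}, and we let $\gamma$ increase to $\lambda$.
\end{proof}

The factor multiplying $\lambda$ in \ref{eq:local} is at least $e-E(\mu)$, with equality only if $u=u_\mu$. Hence $R(\mu,e,u)\geq I(\mu,e)$ and, when $D(\mu)<\infty$,
\begin{equation}\label{eq:strict}
(e,u)\neq(E(\mu),u_\mu)\implies R(\mu,e,u)>D(\mu),\ \text{ with }R(\mu,e,u)=\infty\text{ if $L$ is nef.}
\end{equation}

Since $\EN\geq-1$ and $Z_{N,-\alpha}\leq e^{CN}$, the laws of $Y_N$ are exponentially tight and $R$ has compact sublevel sets. The usual covering argument gives
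\begin{equation}\label{eq:upper}
\limsup_{N\to\infty} N^{-1}\log\Prob\{Y_N\in\mathcal{Z}\}\leq-\inf_{\mathcal{Z}}R\qquad(\mathcal{Z}\text{ closed}).
\end{equation}
We will use the following consequence of \ref{eq:upper} and of the compactness of the sublevel sets. If $G\subset\R\times\cK$ is closed, $M\in\R$ and $R>M$ on $\{\mu\}\times G$, then there are $\eta>0$ and a neighborhood $U$ of $\mu$ such that
\begin{equation}\label{eq:nbhd}
\Prob\{Y_N\in U\times G\}\leq e^{-N(M+2\eta)}\qquad\text{for $N$ large.}
\end{equation}

\subsection{Proof of Theorem \ref{thm:CY}}

Write $\mu^{\otimes N}=e^{N\ell_N}dV^{\otimes N}$, where $\ell_N:=N^{-1}\sum_i\log(\mu/dV)(x_i)$. By the law of large numbers, under $\mu^{\otimes N}$ we have $\delta_N\to\mu$ in probability and $\ell_N\to D(\mu)$ in mean.

Let $G$ be the complement of an open neighborhood of $(E(\mu),u_\mu)$. By \ref{eq:strict} we can apply \ref{eq:nbhd} with $M=D(\mu)$, which gives
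\[
\mu^{\otimes N}\{Y_N\in U\times G,\ \ell_N\leq D(\mu)+\eta\}\leq e^{-N\eta}.
\]
Hence $(\EN,u_N)\to(E(\mu),u_\mu)$ in probability.

It remains to check that $\EN$ is uniformly integrable. Put $h_N:=\alpha\EN-\ell_N-C$, with $C$ as in \ref{eq:crude}. Then $\int e^{Nh_N}\mu^{\otimes N}\leq1$, so the mean of $(h_N)_+$ is at most $1/N$. The inequalities $-\alpha\leq\alpha\EN\leq C+\ell_N+(h_N)_+$ conclude the proof. \qed

\subsection{Proof of Theorem \ref{thm:LDP} (i)}

On a segment joining two measures of finite entropy, $E$ is finite, convex and lsc. It is therefore continuous there.

\begin{lem}\label{lem:approx}
$S(e)$ is finite for every $e\geq0$. Moreover:
\begin{enumerate}
\item[(a)] If $I(\mu,e)<\infty$, there are $\mu_j\to\mu$ with $E(\mu_j)=e$ and $\limsup D(\mu_j)\leq I(\mu,e)$.
\item[(b)] If $D(\mu)<\infty$, there are $\mu_j\to\mu$ with $\limsup D(\mu_j)\leq D(\mu)$, $E(\mu_j)\to E(\mu)$ and $E(\mu_j)>E(\mu)$. If $E(\mu)>0$, there is also such a sequence with $E(\mu_j)<E(\mu)$.
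\end{enumerate}
\end{lem}

\begin{proof}
The normalized restrictions of $dV$ to balls shrinking to a point have finite entropy, and their energies tend to infinity because $E$ is lsc. Joining them to $\MA(u_\theta)$ by segments proves the first claim.

(a) We may assume that $e>E(\mu)$, so that $\lambda<\infty$. By the definition of $\lambda$ there are $t_j\to\infty$ with $dV\{u_\theta<-t_j\}\geq e^{-(\lambda+1/j)t_j}$. Let $\nu_j$ be the normalized restriction of $dV$ to this set. Then $D(\nu_j)\leq(\lambda+1/j)t_j$. Testing \ref{eq:E} with $u_\mu\leq u_\theta$ gives
\[
E\big((1-r)\mu+r\nu_j\big)\geq E(\mu)+r\Big(t_j+\int u_\mu\,\mu\Big).
\]
For $j$ large there is thus $r_j\leq(e-E(\mu))/(t_j+\int u_\mu\,\mu)$ such that $\mu_j:=(1-r_j)\mu+r_j\nu_j$ has energy $e$. We have $r_j\to0$ and, by convexity, $D(\mu_j)\leq D(\mu)+r_jD(\nu_j)\leq I(\mu,e)+o(1)$.

(b) Split $X$ into two sets of $\mu$-measure $1/2$. The normalized restriction $\nu$ of $\mu$ to one of them satisfies $\int u_\mu\,\nu\leq\int u_\mu\,\mu$, and it has finite entropy. For $r\in]0,1]$ the measure $\mu_r:=(1-r)\mu+r\nu$ differs from $\MA(u_\mu)$, so
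\[
E(\mu_r)>\cE(u_\mu)-\int u_\mu\,\mu_r\geq E(\mu).
\]
Let $r\to0$. For the second sequence take $\nu=\MA(u_\theta)$ and use the convexity of $E$.
\end{proof}

The upper bound in Theorem \ref{thm:LDP} (i) follows from \ref{eq:upper}, since $R\geq I$. For the lower bound let $D(\mu)<\infty$, let $U$ be a neighborhood of $(\mu,E(\mu))$ and let $\eta>0$. Then
\[
\Prob\{(\delta_N,\EN)\in U\}\geq e^{-N(D(\mu)+\eta)}\,\mu^{\otimes N}\{(\delta_N,\EN)\in U,\ \ell_N\leq D(\mu)+\eta\},
\]
and the last factor tends to $1$ by Theorem \ref{thm:CY}. This is the lower bound at $(\mu,E(\mu))$, and Lemma \ref{lem:approx} (a) extends it to all $(\mu,e)$.

Since $\cK$ is compact and $R\geq I$, the local rate of $(\delta_N,\EN)$ is at least $I$. By the lower bound it equals $I$. So $I$ is lsc, and it is good by exponential tightness. Finally, $\inf_\mu I(\mu,e)=-S(e)$ by Lemma \ref{lem:approx} (a), and the LDP for $\EN$ follows by contraction. \qed

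\section{The microcanonical ensemble}

\subsection{Proof of Theorem \ref{thm:LDP} (ii)}

For thin shells we need to know that a $\theta$-psh function cannot cross a level too abruptly.

\begin{lem}\label{lem:gap}
There is $C>0$ with the following property. If $v\in\PSH(X,\theta)$, $p,r\in]0,1]$, and both $\{v\leq0\}$ and $\{v\geq0\}$ have $dV$-measure at least $p$, then $dV\{|v|<r\}\geq C^{-1}(pr)^C$.
\end{lem}

\begin{proof}
By \ref{eq:compare} it is enough to prove this for $dV_0$. Put $m:=dV_0\{|v|<r\}$. We may assume that $m\leq p/2$. The truncation $g$ of $v$ to $[-r,r]$ then takes each of the values $\pm r$ on a set of measure at least $p/2$. The Laplacian of $v$ is a measure of uniformly bounded mass, so by Green's formula $\nabla v$ is uniformly bounded in $L^q(dV_0)$ for some $q>1$. With $\bar g$ the mean of $g$, the Poincar\'e inequality gives
\[
pr\leq\int|g-\bar g|\,dV_0\leq C\int_{\{|v|<r\}}|\nabla v|\,dV_0\leq Cm^{1-1/q}.\qedhere
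\]
\end{proof}

We have $I_J(\mu)-S(J)=\inf_{e\in J}I(\mu,e)$. This function of $\mu$ is lsc because $I$ is good, and its infimum is the finite number $-S(J)$. It is therefore enough to prove the large deviation bounds, with this function, for the unnormalized measures $\Prob\{\delta_N\in\cdot\,,\ \EN\in J_N\}$.

The upper bound follows from part (i), since $I$ is good and, for each $\eta>0$, $J_N$ is eventually contained in the closed $\eta$-neighborhood of $J$. For the lower bound, let $U\subset\cP(X)$ be open, $\mu\in U$ and $e\in J$, with $I(\mu,e)<\infty$. We must show that
\begin{equation}\label{eq:lower}
\liminf_{N\to\infty}N^{-1}\log\Prob\{\delta_N\in U,\ \EN\in J_N\}\geq-I(\mu,e).
\end{equation}
By Lemma \ref{lem:approx} and the assumption $b>0$, we may assume that $E(\mu)=e>0$. Choose $m_N\to e$ and $r_N\in]0,1]$ with $r_N\geq \exp(-o(N))$ and $]m_N-r_N,m_N+r_N[\subset J_N$. Fix $\eta>0$. By Lemma \ref{lem:approx} (b) there are measures $\mu^\pm$ such that the segment between them lies in $U$ and
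\[
E(\mu^-)<e<E(\mu^+),\qquad D(\mu^\pm)\leq D(\mu)+\eta.
\]

We pass from a sample of $\mu^-$ to a sample of $\mu^+$ one point at a time. Let $\xi_i^\pm$, $1\leq i\leq N$, be independent with laws $\mu^\pm$ and put
\[
z^j:=(\xi_1^+,\dots,\xi_j^+,\xi_{j+1}^-,\dots,\xi_N^-),\qquad0\leq j\leq N.
\]
For $j\geq1$ let $\hat z^j\in X^{N-1}$ consist of the points common to $z^{j-1}$ and $z^j$, and let $\pi_j$ be its law. Call $z\in X^{N-1}$ \emph{$j$-good} if $\delta_N(z,y)\in U$ for all $y\in X$ and the density of $\pi_j$ with respect to $dV^{\otimes(N-1)}$ is at most $e^{N(D(\mu)+2\eta)}$ at $z$.

The largest modulus of the first $N$ partial sums of a centered integrable i.i.d. sequence is $o(N)$ in probability. Apply this to the logarithms of the densities of $\mu^\pm$ and to continuous test functions. It shows that, with probability tending to $1$, $\hat z^j$ is $j$-good for all $j$. By Theorem \ref{thm:CY}, with probability tending to $1$ we also have $\EN(z^0)\leq m_N<\EN(z^N)$. So for $N$ large there is an index $j$ such that, with probability at least $1/(2N)$,
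\[
\hat z^j\text{ is $j$-good}\quad\text{and}\quad\EN(z^{j-1})\leq m_N<\EN(z^j).
\]
Put $v_z(y):=N(m_N-\EN(z,y))$, which is $\theta$-psh or identically $-\infty$. Given $\hat z^j=z$, the two inequalities have conditional probability $\mu^-\{v_z\geq0\}\,\mu^+\{v_z<0\}$. Let $G$ be the set of $j$-good $z$ for which this product is at least $1/(4N)$. Then $\pi_j(G)\geq1/(4N)$, and hence
\[
dV^{\otimes(N-1)}(G)\geq(4N)^{-1}e^{-N(D(\mu)+2\eta)}.
\]

Next, any set $B$ with $\mu^\pm(B)\geq1/(4N)$ satisfies $dV(B)\geq \exp(-o(N))$, uniformly in $B$. Indeed, after shrinking $B$ we may assume that $\mu^\pm(B)=1/(4N)$. Jensen's inequality and the integrability of $\log(\mu^\pm/dV)$ with respect to $\mu^\pm$ then give
\[
\mu^\pm(B)\log\frac{\mu^\pm(B)}{dV(B)}\leq\int_B\log(\mu^\pm/dV)\,\mu^\pm=o(1).
\]
Lemma \ref{lem:gap} thus yields $dV\{|v_z|<r_N\}\geq \exp(-o(N))$, uniformly for $z\in G$. If $z\in G$ and $|v_z(y)|<r_N$, then $\delta_N(z,y)\in U$ and $\EN(z,y)\in J_N$. Fubini's theorem now gives \ref{eq:lower}, since $\eta$ was arbitrary. \qed

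\subsection{Proof of Theorem \ref{thm:micro}}

Let $\epsilon:=\lim\epsilon_N$ and apply Theorem \ref{thm:LDP} (ii), where $J$ has end points $e-\epsilon,e$ or $e,e+\epsilon$.

Suppose that $D(\mu)<\infty$ and that either $E(\mu)<e\leq e_0$ or $E(\mu)>e\geq e_0$. Then $\mu\neq dV$, and $(1-r)\mu+r\,dV$ has energy $e$ for some $r\in]0,1]$. By concavity $S(e)\geq(1-r)S(\mu)>S(\mu)$. In particular $S(J)=S(e)$, which gives the asymptotics of the volume.

The rate function $I_J$ vanishes on $\mathcal{M}^e$. Conversely, if $I_J(\mu)=0$, then $S(\mu)\geq S(e)$. Moreover $E(\mu)\leq e$ for a shell of the first kind, and $E(\mu)\geq e$ for a shell of the second kind when $\lambda=\infty$. The previous paragraph forces $E(\mu)=e$, so $\mu\in\mathcal{M}^e$. Thus $\mathcal{M}^e$ is the set of minimizers of an lsc function on a compact space, and it is compact and non-empty. The infimum of $I_J$ over $\{d(\cdot,\mathcal{M}^e)\geq\eta\}$ is strictly positive, which gives the exponential estimate. \qed

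\subsection{Proof of Corollary \ref{cor:fano}}

\begin{lem}\label{lem:hyp}
Let $L$ be nef and let $\nu_N=g_N\,dV^{\otimes N}$ be probability measures with $\int g_N^p\,dV^{\otimes N}\leq e^{CN}$ for some $p>1$. If $\delta_N\to\mu$ exponentially in probability under $\nu_N$, where $D(\mu)<\infty$, then $u_N\to u_\mu$ exponentially in probability.
\end{lem}

\begin{proof}
Fix $\eta>0$ and $M>0$. By \ref{eq:strict} and \ref{eq:nbhd} there is a neighborhood $U$ of $\mu$ such that the event $\{\delta_N\in U,\ \|u_N-u_\mu\|_{L^1}\geq\eta\}$ has $dV^{\otimes N}$-measure at most $e^{-MN}$ for $N$ large. If $M$ is large enough, its $\nu_N$-measure is at most $e^{-N}$, by H\"older's inequality. The $\nu_N$-measure of $\{\delta_N\notin U\}$ is exponentially small by assumption.
\end{proof}

The pull-back of $-K_X$ to a resolution is big and nef, and $\mathcal{M}^e=\{\mu^e\}$ in the cases \ref{eq:cases}. So the statements about the volume and about $\delta_N$ follow from Theorem \ref{thm:micro}. The densities of the microcanonical measures are bounded by $e^{CN}$, and Lemma \ref{lem:hyp} gives the convergence of $k^{-1}[H_N]$. \qed

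\section{The canonical ensemble}\label{sec:can}

\subsection{Proof of Theorem \ref{thm:canonical}}

Let $\beta>-\delta^A$ and fix $p>1$ with $p\beta>-\delta^A$. Then $Z_{N,p\beta}\leq e^{CN}$ for $N$ large. This follows from Proposition \ref{prop:Z} if $\beta<0$, and from $\EN\geq-1$ if $\beta\geq0$. Since $\beta>-\lambda$,
\[
\inf_{e\in\R}\big(I(\mu,e)+\beta e\big)=F_\beta(\mu),
\]
and likewise for $p\beta$.

The bound on $Z_{N,p\beta}$ is the moment condition in Varadhan's lemma \cite[Thm 4.3.1]{DZ} for the function $(\mu,e)\mapsto\Phi(\mu)-\beta e$, where $\Phi$ is any continuous function on $\cP(X)$. By Theorem \ref{thm:LDP} (i),
\[
\lim_{N\to\infty}N^{-1}\log\int e^{N\Phi(\delta_N)-\beta N\EN}dV^{\otimes N}=\sup_{\cP(X)}(\Phi-F_\beta).
\]
The case $\Phi=0$ is the convergence of the partition functions. Moreover,
\[
I(\mu,e)+\beta e\geq(1-1/p)I(\mu,e)+F(p\beta)/p.
\]
So the left hand side has compact sublevel sets, and hence $F_\beta$ is lsc. The limits above are then equivalent to the asserted LDP on the compact space $\cP(X)$ \cite[Section 4.4]{DZ}.

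For any $\beta$, the lower bound in Theorem \ref{thm:LDP} (i) gives $\liminf N^{-1}\log Z_{N,\beta}\geq-F_\beta(\mu)$ for all $\mu$. This proves the last statement of the theorem. \qed

\subsection{Proof of Corollary \ref{cor:gibbs}}\label{sec:gibbs}

Proposition \ref{prop:Z} gives $\liminf\gamma_N\geq\delta^A$. For completeness we recall why $\limsup\gamma_N\leq\delta$ \cite{FO}. By definition, $\delta=\inf_GA(G)/S_L(G)$, where $G$ ranges over the prime divisors on smooth models over $X$. Here the log discrepancy $A(G)$ is determined by the condition that $dV$ have density comparable to $|z|^{2A(G)-2}$ near a general point of $G=\{z=0\}$, and
\[
S_L(G):=\vol(L)^{-1}\int_0^\infty\vol(L-tG)\,dt.
\]
A basis of $H^0(X,kL)$ adapted to the order of vanishing along $G$ has total order $m_k=Nk(S_L(G)+o(1))$ \cite{BJ}. Consider the configurations all of whose points lie in the part $\{|z|<r\}$ of a small chart. For fixed $k$ they form a set of volume comparable to $r^{2NA(G)}$, on which $\|\Psi\|=O(r^{m_k})$. Letting $r\to0$ gives $\gamma_N\leq NkA(G)/m_k$, and hence $\limsup\gamma_N\leq\delta$.

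If $X$ and $dV$ are smooth and $L$ is ample, then by \ref{eq:dual} $\delta^A$ is the optimal exponent in the Moser-Trudinger inequality. This exponent equals $\delta$ by \cite{Z}, which proves the first point.

Finally, consider the Fano setup. If $\liminf\gamma_N>1$, then $\delta>1$ and the pair is K-stable \cite{FO,BJ}. Conversely, a K-stable pair is uniformly K-stable \cite{LXZ}, so its Mabuchi functional $F_{-1}$ is coercive \cite{LTW}. That is, $\delta^A>1$, and hence $\liminf\gamma_N>1$. In this case the K\"ahler-Einstein metric is unique and its normalized volume form is the only minimizer of $F_{-1}$ \cite{BBEGZ}. Theorem \ref{thm:canonical} with $\beta=-1$ gives the exponential convergence of $\delta_N$. By Proposition \ref{prop:Z}, Lemma \ref{lem:hyp} applies to $\nu_{-1}^{(N)}$ with any $p\in]1,\delta^A[$, and it gives the convergence of $k^{-1}[H_N]$. \qed

\end{document}
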